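\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\Aut}{\operatorname{Aut}}
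\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\SheafEnd}{{\mathcal E}nd}
\newcommand{\SheafExt}{{\mathcal E}xt}
\newcommand{\SheafHom}{{\mathcal H}om}

\begin{document}
\title[Conjugates of compact hyperk\"{a}hler manifolds]
{On the Galois conjugates of irreducible holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a projective irreducible holomorphic symplectic manifold with $b_2\geq 5$ is deformation equivalent to its conjugate under every automorphism of $\CC$ which fixes an explicit real cyclotomic field. The absolute Galois group thus acts on the deformation types of such manifolds through an abelian quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

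A compact K\"{a}hler manifold $X$ is called {\em irreducible holomorphic symplectic} if its fundamental group is trivial and its holomorphic $2$-forms are the multiples of a single symplectic form $\omega$. Let $2n$ be its dimension. The Beauville-Bogomolov-Fujiki pairing on $H^2(X,\ZZ)$ satisfies
\begin{equation}
\label{eq-fujiki}
\int_X x^{2n}=c_X(2n-1)!!\,(x,x)^n
\end{equation}
for a positive rational number $c_X$. Every deformation type contains projective manifolds, and bimeromorphic manifolds have the same deformation type \cite{Hu}.

Given a complex projective manifold $X$ and a field automorphism $\sigma$ of $\CC$, the {\em conjugate} $X^\sigma$ is obtained by applying $\sigma$ to the coefficients of the equations of $X$. Serre discovered that $X$ and $X^\sigma$ need not be homeomorphic \cite{Se}. If $X$ is irreducible holomorphic symplectic, then so is $X^\sigma$, and its deformation type depends only on $\sigma$ and on the deformation type of $X$ (Lemma \ref{lem-action}). Complex conjugation fixes every type, because antipodal fibers of a twistor family are complex conjugate. We are concerned here with the remaining automorphisms.

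By a {\em Lagrangian fibration} we mean a surjective morphism $\pi:X\rightarrow\PP^n$ with connected Lagrangian fibers. When $b_2\geq 5$, every deformation type contains a manifold with such a fibration. This follows from the recent proofs of the SYZ conjecture \cite{EM} and of the conjecture that the base is a projective space \cite{OAI,Kim}. For a smooth fiber $A$, the image of $H^2(X,\ZZ)\rightarrow H^2(A,\ZZ)$ is generated by a polarization, of some type $(d_1,\dots,d_n)$ with $d_1\mid\cdots\mid d_n$. We call $e:=d_n$ the {\em exponent} of the fibration. We can now state our result.

\begin{thm}
\label{thm-main}
Let $X$ be a projective irreducible holomorphic symplectic manifold with $b_2(X)\geq 5$. Let $e$ be the exponent of a Lagrangian fibration on some deformation of $X$. If $\sigma\in\Aut(\CC)$ fixes the algebraic number $\cos(\pi/e)$, then $X^\sigma$ is deformation equivalent, and hence diffeomorphic, to $X$.
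\end{thm}

The proof is completed in section \ref{sec-lifting}. The following consequence is immediate.

\begin{cor}
\label{cor-abelian}
The action of $\Aut(\CC)$ on the set of deformation types of irreducible holomorphic symplectic manifolds with $b_2\geq 5$ factors through the Galois group of the maximal real abelian extension of $\QQ$. The cardinality of the orbit of a type divides $[\QQ(\cos(\pi/e)):\QQ]$. In particular, if $e\leq 3$, then all conjugates of $X$ are deformation equivalent.
\end{cor}

We do not determine whether the remaining abelian action is trivial when $e>3$. See Remark \ref{rem-congruence}.

Here is an outline of the argument. By Chebotarev's theorem it suffices to compare the lifts to characteristic zero of a reduction $Z$ of $X$ modulo a large prime $p$ with the lifts of its Frobenius twist $Z'$. We choose $Z$ to be ordinary and to have a Lagrangian fibration. Its symplectic form is then \'{e}tale locally a sum of terms $\dlog u\wedge\dlog v$, and so $\OO_Z$ deforms locally to a quantum torus at a $p$-th root of unity. The local deformations form a gerbe, which we show has global objects (Proposition \ref{prop-quantization}). The center of such an object is a lift $Y$ of $Z'$, over which it becomes an Azumaya algebra $\A$. This deformation from $Z$ to $(Y,\A)$ plays for Frobenius the role which the twistor line plays for complex conjugation.

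Away from a subset of codimension two, $Z$ is a moduli space of stable sheaves on its own fibers (Proposition \ref{prop-kernel}). We choose $\A$ so that these sheaves lift to $\A$-modules (Lemma \ref{lem-choice}). If $p\equiv 1$ modulo $2e$, then the moduli space of the lifted modules is birational to a degenerate twistor deformation of $Y$ (Lemma \ref{lem-twist}). A count of sections shows that it is also birational to a smooth projective lift of $Z$ (Lemma \ref{lem-lift}). The two deformation types therefore agree.

\begin{example}
The field in Theorem \ref{thm-main} is bounded by topological invariants. Let $x\in H^2(X,\ZZ)$ be a primitive isotropic class and let $m>0$ generate the ideal $(x,H^2(X,\ZZ))$. On some deformation, $\pm x$ is the pullback of the hyperplane class by a Lagrangian fibration (see \cite[Sec. 1]{KOS} for the primitivity of this pullback). Equation (\ref{eq-fujiki}) gives $d_1\cdots d_n=c_Xm^n$, so $e$ divides $c_Xm^n$. If $X$ has the lattice and the constant $c_X$ of the Hilbert scheme of points on a $K3$ surface, or of O'Grady's tenfold, then we can take $e=1$. All conjugates of such an $X$ are thus deformation equivalent, whether or not $X$ is of a known type.
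\end{example}

Corollary \ref{cor-abelian} is in contrast with the behavior of other classes of varieties. The absolute Galois group acts faithfully on the components of moduli spaces of surfaces of general type \cite{EV,BCG}. Conjugate varieties may have different real cohomology rings \cite{Ch}, even when they are simply connected \cite{Sch}. Each of the known deformation types of irreducible holomorphic symplectic manifolds has a member defined over $\QQ$, but there is no classification of the types. The problem of comparing the types obtained from different complex embeddings of a ground field arises in the arithmetic of these varieties, see for example \cite{FLTZ}. For an arbitrary type we know of no earlier restriction on the Galois action, beyond the finiteness of its orbits and the triviality of complex conjugation.

Our quantization is a multiplicative analogue, in mixed characteristic, of the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BK}, who treat locally exact symplectic forms. The exchange of Brauer classes and twists of a torus fibration is due to Donagi and Pantev in the elliptic case \cite{DP}. Twistor lines in positive characteristic were studied for supersingular $K3$ surfaces by Bragg and Lieblich \cite{BL}.

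\section{Stable sheaves on the fibers of a Lagrangian fibration}
\label{sec-sheaves}

All irreducible holomorphic symplectic manifolds below have $b_2\geq 5$. We assume that $n\geq 2$, as there is only one deformation type of $K3$ surfaces. Line bundles and their first Chern classes are denoted by the same letter. We begin with a known fact.

\begin{lem}
\label{lem-action}
If $X_1$ and $X_2$ are projective and deformation equivalent, then so are $X_1^\sigma$ and $X_2^\sigma$.
\end{lem}

\begin{proof}
Call two projective manifolds {\em linked} if a chain of smooth projective families over connected varieties joins them. Conjugation preserves this relation. The fibers of a connected polarized analytic family are linked, via the Hilbert scheme. Projective fibers are dense in a Kuranishi family, so it suffices to link all those which are close to its central fiber.

Choose two independent K\"{a}hler classes $\kappa,\kappa'$ on the central fiber and a small ball in the base. For rational classes $h,h'$ close to $\kappa,\kappa'$, the loci in the ball where they have type $(1,1)$ are connected hypersurfaces, along which they are ample. These two hypersurfaces meet, by transversality. Fix $h$. A projective fiber close to the center is linked to a nearby fiber of maximal Picard rank, and the latter carries a rational $(1,1)$-class $h'$ close to $\kappa'$. It is thus linked to the fibers polarized by $h$.
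\end{proof}

Let $\pi:X\rightarrow B:=\PP^n$ be a Lagrangian fibration and set $L:=\pi^*\OO(1)$. A holomorphic $1$-form $\xi$ on an open set $U\subset B$ is dual, via $\omega$, to a vertical vector field. Let $g_\xi$ be its flow at time one, an automorphism of $\pi^{-1}(U)$. We use the following results.
\begin{enumerate}
\item[(F1)] The morphism $\pi$ is flat, and it extends to the small deformations of $X$ on which $L$ stays of type $(1,1)$. The sheaves $R^i\pi_*\OO_X$ are locally free. Contraction of vertical vector fields with an ample class gives an isomorphism $\Omega^1_B\cong R^1\pi_*\OO_X$ \cite{Mat1,Mat2,Mat3}.
\item[(F2)] Given a \v{C}ech cocycle $\xi=(\xi_{ij})$ with values in $\Omega^1_B$, reglue $X$ by the automorphisms $g_{\xi_{ij}}$. The resulting manifolds $X_\xi$ form the {\em degenerate twistor family} over $H^1(B,\Omega^1_B)\cong\CC$, whose periods are $\omega+tL$ \cite{Mar,AR}. They are all K\"{a}hler \cite{SV}.
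\item[(F3)] If $X$ is projective of Picard rank $2$, then the fiber over a general point of each component of the discriminant divisor is reduced \cite[Cor. 1.2]{KOS}.
\end{enumerate}

Let $e$ be the exponent of $\pi$. Choose a class in $H^2(X,\ZZ)$ which restricts to the positive generator on a smooth fiber. It becomes of type $(1,1)$ on a member of the family (F2). A very general small deformation preserving this class and $L$ has Picard rank $2$, and it is projective by \cite{Hu}. On it our class is relatively ample. Adding a multiple of $L$, we may thus assume that
\begin{equation}
\label{eq-assumption}
\begin{array}{c}
\Pic(X)_\QQ \mbox{ is spanned by } L \mbox{ and an ample line bundle } M, \mbox{ and}\\
M \mbox{ generates the image of } H^2(X,\ZZ) \mbox{ in a smooth fiber.}
\end{array}
\end{equation}

Set $c:=2e$. A smooth fiber $A$ is a torsor under an abelian variety $A^0$. There is a unique isogeny $\psi:\widehat{A}\rightarrow A^0$ with $\psi\varphi_M=e$. The pullback $N$ of the Poincar\'{e} bundle by $(1,\psi)$ is an ample line bundle on $\widehat{A}$ with $\varphi_N\varphi_M=c$. The Fourier-Mukai transform of $N^{-1}$ is, up to shift, a simple semi-homogeneous vector bundle $V$ on $A^0$, with
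\[
r:=\operatorname{rank}(V)=\frac{c^n}{d_1\cdots d_n},\qquad \frac{c_1(V)}{r}=\frac{M}{c},\qquad \chi(V)=1.
\]
For $x\in A$ let $V_x$ be the pullback of $V$ by $y\mapsto y-x$. These bundles are Gieseker stable. The map $x\mapsto V_x$ identifies $A$ with the moduli space of all simple semi-homogeneous bundles on $A$ of slope $M/c$ \cite{Mu1,Mu2}. The construction is canonical, so it can be carried out in the family of smooth fibers.

Let $\cP_\xi$ be the line bundle on $\pi^{-1}(U)$ obtained by exponentiating the contraction of the vector field of $\xi$ with the Atiyah class of $M$. With the appropriate sign, we have
\begin{equation}
\label{eq-semi-homogeneous}
g_\xi^*V_x\cong V_x\otimes\cP_{\xi/c}.
\end{equation}

Let $\ell\subset B$ be a general line. Then $X_\ell:=\pi^{-1}(\ell)$ is smooth of dimension $n+1$. Fix $b\in\ell$ and affine coordinates near $b$, of which $n-1$ cut out $\ell$. If $X_b$ is singular, let $\fk$ be the span of the differentials of these $n-1$ coordinates. If $X_b$ is smooth, use all $n$ coordinates. In either case the vector field of a non-zero element of $\fk$ has no zero on $X_b$.

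\begin{lem}
\label{lem-vanishing}
Let $G$ be a coherent sheaf on $X_\ell$, supported on $X_b$, with $g_\xi^*G\cong G$ for all $\xi\in\fk$. Then $H^*(G\otimes\cP_\xi)=0$ for all but countably many $\xi\in\fk$.
\end{lem}

\begin{proof}
Let $D$ be the normalization of an irreducible $\fk$-invariant subvariety of $X_b$. All orbits have dimension at least $n-1$, so $D$ is smooth. A vector field without zeros on a projective manifold acts non-trivially on the Albanese variety, and its contraction with an ample class is non-zero \cite{Li}. Hence $\xi\mapsto\cP_\xi|_D$ has countable kernel.

We claim that $\fk$ acts transitively on the Albanese variety of $D$ (compare \cite{HO}). This is clear if $D$ is an orbit. Otherwise $X_b$ is singular and $D$ normalizes one of its components. The fiber is reduced, by (F3), and it is connected with trivial dualizing sheaf. Each component meets the singular locus in an invariant subset, hence in a divisor. So $-K_D$ is the non-zero conductor divisor, and the Albanese image of $D$ has dimension less than $n$. This image is therefore a single orbit, which proves the claim.

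Filter $G$ by the powers of the ideal of its support, and compare each graded piece with its pullback to the normalization. These operations preserve invariance. By induction on the support we may thus assume that $G$ is a sheaf on some $D$. Its higher direct images on the Albanese variety are homogeneous bundles, which are filtered by line bundles of degree zero \cite{Mu1}. Their twists by all but finitely many elements of $\Pic^0(D)$ are acyclic.
\end{proof}

\begin{prop}
\label{prop-kernel}
There is a Zariski open set $B^\circ\subset B$, with complement of codimension at least $2$, with the following property. Set $X^\circ:=\pi^{-1}(B^\circ)$. The family $\{V_x\}$ extends to a sheaf $\K$ on $X^\circ\times_B X^\circ$, flat over the first factor, whose members $\K_x$ are $M$-stable and whose integral functor is fully faithful. In particular, the sheaves $\K_x$ are pairwise non-isomorphic and
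\begin{equation}
\label{eq-ext}
\Ext^i_X(\K_x,\K_x)\cong\wedge^iT_xX.
\end{equation}
\end{prop}

\begin{proof}
As $\chi(V_x)=1$, semistable sheaves with the Hilbert polynomial of $V_x$ are stable. Their relative moduli space over $B$ is thus projective and fine \cite{Si}. Let $J$ be the closure of the family $\{V_x\}$ in this space, with its reduced structure, and let $P_y$ be the sheaf corresponding to $y\in J$. By Bertini's theorem the restriction $J_\ell$ to a general line is integral of dimension $n+1$.

We use the criterion of Bridgeland and Maciocia \cite[Theorem 6.1]{BM}; see also \cite{BI} and \cite[Sec. 6]{BKR}. The canonical bundle of $X_\ell$ is pulled back from $\ell$. The criterion then states that $J_\ell$ is smooth, and that the universal sheaf induces an equivalence $D^b(J_\ell)\cong D^b(X_\ell)$, provided that
\[
\Gamma:=\{(y,y')\in J_\ell\times J_\ell \ : \ \Ext^*_{X_\ell}(P_y,P_{y'})\neq 0\}
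\]
has dimension at most $n+2$. We bound this dimension by a group action, as in \cite{Ar}. Fix $y$ over $b\in\ell$. The fiber $\Gamma_y$ lies in the $n$-dimensional scheme $J_b$. Equation (\ref{eq-semi-homogeneous}) holds for all the sheaves $P_{y'}$, because the moduli space is separated. So $\fk$ acts on $J_b$ by tensor product with $\cP_\xi$, and Lemma \ref{lem-vanishing} applies to the sheaves $\SheafExt^j(P_y,P_{y'})$. It shows that the action map $\fk\times\Gamma_y\rightarrow J_b$ has countable fibers. Hence $\dim\Gamma_y\leq 1$, as required.

The equivalence commutes with Serre functors and with tensor product by $\OO_\ell(1)$. So the canonical bundles of $J_\ell$ and $X_\ell$ are both pulled back from $\OO_\ell(n-1)$. They are nef, and so the birational map $J_\ell\dashrightarrow X_\ell$ is an isomorphism in codimension one. The strict transform of a relatively ample divisor on $J$ is relatively ample on $X$, by (\ref{eq-assumption}). The map is therefore an isomorphism.

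Now $J$ is smooth along the smooth complete intersection $J_\ell$. The graph of $J\dashrightarrow X$ is irreducible over the general line $\ell$, so its two projections are finite over a neighborhood of $\ell$. By Zariski's main theorem, $J\cong X$ over such a neighborhood. The kernel of the composition of the integral functor with its adjoint commutes with restriction to $\ell$. The adjunction morphism is an isomorphism over $\ell$, hence over a neighborhood $B^\circ$ of $\ell$. The complement of $B^\circ$ contains no divisor, since it misses a line.
\end{proof}

We record two properties of $\K$. Normalize it so that $\det Rp_{1*}\K$ is trivial, which is possible since $\chi(\K_x)=1$. The line bundle
\begin{equation}
\label{eq-lambda}
\lambda:=\det Rp_{1*}(\K\otimes p_2^*M^{-1})
\end{equation}
extends to $X$. On a smooth fiber, $Rp_{1*}(\K\otimes p_2^*M^{j})$ has rank $(1+cj)^n$ and first Chern class $j(1+cj)^{n-1}M$, by Riemann-Roch. Hence
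\begin{equation}
\label{eq-lambda-class}
\lambda\equiv\pm(c-1)^{n-1}M \pmod{\QQ L}.
\end{equation}

Next, contraction with the Atiyah classes of $M$ and of the sheaves $\K_x$ defines, by (\ref{eq-ext}), a linear map
\begin{equation}
\label{eq-obstruction-map}
H^1(X,T_X)\longrightarrow H^2(X,\OO_X)\oplus H^0(X^\circ,\wedge^2T_X).
\end{equation}
Both summands are one dimensional. Identify $H^1(T_X)$ with $H^{1,1}(X)$ via $\omega$. The first component is a non-zero multiple of $(\bullet,M)$. If $(\eta,L)\neq0$, then the contraction of $\eta$ with $ch_n(\K_x)=rL^n$ is a non-zero multiple of $\bar{\omega}L^{n-1}\neq 0$. So the second component does not vanish at $\eta$, by \cite[Sec. 4]{BF}, and it is thus a non-zero multiple of $(\bullet,L)$. Consequently, {\em the map (\ref{eq-obstruction-map}) restricts to an isomorphism on the span of $M$ and $L$.}

\section{The gerbe of quantizations}
\label{sec-gerbe}

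Let $p$ be an odd prime, $k:=\overline{\mathbb F}_p$, and $W:=W(k)$. Let $\zeta$ be a primitive $p$-th root of unity. The ring $\fo:=W[\zeta]$ has uniformizer $\hbar:=\zeta-1$.

In this section $Z$ is a smooth projective $k$-variety of dimension $2n$ with a closed non-degenerate $2$-form $\omega$. Let $F:Z\rightarrow Z'$ be the relative Frobenius morphism. We identify the \'{e}tale sites of $Z$ and $Z'$, and we identify $\OO_{Z'}$ with $\OO^p\subset\OO:=\OO_Z$. We make three assumptions.
\begin{enumerate}
\item[(Q1)] The Cartier operator fixes $\omega$.
\item[(Q2)] $H^1(Z,\OO)=H^3(Z,\OO)=0$, and Frobenius is bijective on $H^2(Z,\OO)$.
\item[(Q3)] The deformations of $Z'$ over Artinian $W$-algebras are unobstructed.
\end{enumerate}
Note that (Q2) implies $H^2(Z,\OO/\OO^p)=0$.

\begin{defi}
A {\em frame} on an \'{e}tale open set of $Z$ is a tuple of units $u_1,\dots,u_{2n}$ such that $\omega=\sum_{i=1}^n\dlog u_i\wedge\dlog u_{n+i}$.
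\end{defi}

Equivalently, the Poisson brackets are $\{u_i,u_j\}=\epsilon_{ij}u_iu_j$, where $(\epsilon_{ij})$ is the standard symplectic matrix. A frame is a system of \'{e}tale coordinates. For general normal forms of $2$-forms on truncated polynomial algebras, of which the next proof uses a special case, see \cite{Sk}.

\begin{lem}
\label{lem-darboux}
Frames exist \'{e}tale locally.
\end{lem}

\begin{proof}
For a $Z'$-scheme $T$, the algebra $\OO_T\otimes F_*\OO_Z$ is locally of the form $\OO_T[s_1,\dots,s_{2n}]/(s_i^p-t_i)$. Consider its de Rham complex over $\OO_T$, and the inverse Cartier map
\[
C^{-1}(f\,dg\wedge dh):=[f^p(gh)^{p-1}dg\wedge dh]
\]
from $2$-forms to cohomology classes. Let $\Sigma\rightarrow Z'$ be the scheme of closed non-degenerate $2$-forms $\eta$ with $[\eta]=C^{-1}(\eta)$. The map $\eta\mapsto[\eta]$ is a surjection of vector bundles, and $C^{-1}$ has zero differential. So $\Sigma$ is smooth over $Z'$, and its relative tangent spaces consist of the exact $2$-forms.

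Let $\Sigma'\rightarrow Z'$ be the smooth scheme of tuples of units $u_i$ whose differentials form a basis. The formula $\sum\dlog u_i\wedge\dlog u_{n+i}$ defines a morphism $\Sigma'\rightarrow\Sigma$. Its relative differential sends $(a_iu_i)_i$ to
\[
d\sum_{i=1}^n(a_i\dlog u_{n+i}-a_{n+i}\dlog u_i).
\]
This is surjective, and so the morphism is smooth.

It remains to see that $\Sigma'\rightarrow\Sigma$ is surjective. Over a closed point the algebra is $k[s]/(s_i^p)$. A closed $2$-form is uniquely the sum of an exact form and of $\sum_{i<j}\gamma_{ij}(s_is_j)^{p-1}ds_i\wedge ds_j$ with $\gamma_{ij}\in k$. The equation of $\Sigma$ says that the $\gamma_{ij}$ are the $p$-th powers of the constant coefficients of the exact part. Hence the fiber of $\Sigma$ is open in an affine space. The smooth group of substitutions $s_i\mapsto f_i(s)$, $f_i(0)=0$, with invertible linear part acts on this fiber. The tangent space to any orbit contains the differentials of all $1$-forms vanishing at the origin, and these are all the exact $2$-forms. So every orbit is open, and there is only one. This proves surjectivity.

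By (Q1), $\omega$ is a section of $\Sigma$. It thus lifts to $\Sigma'$ \'{e}tale locally.
\end{proof}

Let $(u_i)$ be a frame on an affine \'{e}tale open set $U$. The ring $\OO(U)^p$ is \'{e}tale over $k[t_1^{\pm1},\dots,t_{2n}^{\pm1}]$, with $t_i=u_i^p$. Let $R$ be its unique complete formally \'{e}tale lift over $\fo[t_1^{\pm1},\dots,t_{2n}^{\pm1}]$. The {\em chart} associated to the frame is the algebra
\[
A:=R\langle x_1,\dots,x_{2n}\rangle/(x_i^p-t_i,\ x_ix_j-\zeta^{\epsilon_{ij}}x_jx_i).
\]
It defines a sheaf on the \'{e}tale site of $U$. It is free over its center $R$, on the monomials $x^a$ with $0\leq a_i<p$, and $A[1/p]$ is an Azumaya algebra. The assignment $x_i\mapsto u_i$ identifies $A/\hbar$ with $\OO(U)$, and $\hbar^{-1}[\bullet,\bullet]$ reduces to the Poisson bracket.

Let $\tau:A\rightarrow R$ be the coefficient of the monomial $1$. Then $p^{2n}\tau$ is the trace of left multiplication. We write $\det$ for the determinant of left multiplication. Modulo $\hbar$, the map $\tau$ is the projection $\OO\rightarrow\OO^p$ whose kernel is spanned by Poisson brackets. This projection does not depend on the frame. For $m\geq 2$ the logarithm converges on $1+\hbar^mA$, and
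\begin{equation}
\label{eq-log}
p^{-2n}\log\det(1+\hbar^ma)=\tau(\log(1+\hbar^ma))\equiv\hbar^m\tau(a)\pmod{\hbar^{m+1}}.
\end{equation}

\begin{lem}
\label{lem-hensel}
Let $m\geq 1$. Let $y_1,\dots,y_{2n}\in A$ lift a frame $(v_i)$ and satisfy $y_iy_j\equiv\zeta^{\epsilon_{ij}}y_jy_i$ modulo $\hbar^{m+1}$. Then there are elements, congruent to the $y_i$ modulo $\hbar^m$, which satisfy these relations exactly.
\end{lem}

\begin{proof}
Write $\zeta^{-\epsilon_{ij}}y_iy_jy_i^{-1}y_j^{-1}=1+\hbar^{m+1}\rho_{ij}$. Conjugation by $y_i$ is congruent to $1+\hbar\partial_i$ modulo $\hbar^2$, where $\partial_i:=v_i^{-1}\{v_i,\bullet\}$. Comparing the two ways of reordering $y_iy_jy_l$ into $y_ly_jy_i$, we get
\[
\partial_i\rho_{jl}-\partial_j\rho_{il}+\partial_l\rho_{ij}\equiv0\pmod\hbar.
\]
So the reduction of $(\rho_{ij})$ is a $2$-cocycle in the Koszul complex of the commuting operators $\partial_i$ on $\OO=\bigoplus_a\OO^pv^a$. The summands with $a\neq0$ are exact, because some $\partial_i$ acts on $v^a$ by a non-zero scalar. The component with $a=0$ is the reduction of $\tau(\rho_{ij})$. It vanishes by (\ref{eq-log}), since $\det(1+\hbar^{m+1}\rho_{ij})=1$.

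The cocycle is thus a coboundary. Replacing $y_i$ by $(1+\hbar^ma_i)y_i$ adds $\partial_ia_j-\partial_ja_i$ to $\rho_{ij}$ modulo $\hbar$. We can therefore achieve the relations modulo $\hbar^{m+2}$. Iterate and pass to the limit.
\end{proof}

For $m=1$ the hypothesis holds for arbitrary lifts of $(v_i)$. If the $y_i$ satisfy the relations exactly, then the elements $y_i^p$ are central, since the $y_i$ generate $A$ over $R$. By formal \'{e}taleness, the $y_i$ define an isomorphism from the chart of $(v_i)$ onto $A$, which is the identity modulo $\hbar$.

Let $\GG$ be the stack of sheaves of $\fo$-algebras, with an identification of their reduction modulo $\hbar$ with $\OO$, which are locally isomorphic to charts. Lemmas \ref{lem-darboux} and \ref{lem-hensel} show that $\GG$ is a gerbe on the \'{e}tale site of $Z$. Let $\Aut_m$ be the sheaf of automorphisms of a chart which are congruent to the identity modulo $\hbar^m$. Let $\T\subset T_Z$ be the sheaf of vector fields which preserve the Poisson bracket. Contraction with $\omega$ identifies $\T$ with the sheaf of closed $1$-forms.

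\begin{lem}
\label{lem-automorphisms}
For $m\geq 1$ the leading term gives an isomorphism $\Aut_m/\Aut_{m+1}\cong\T$. For $m\geq2$, an automorphism with leading term $\xi$ acts on $R$ as $1+p\hbar^m\bar{\xi}$ modulo $p\hbar^{m+1}$, where $\xi\mapsto\bar{\xi}$ fits in an exact sequence
\begin{equation}
\label{eq-band}
0\rightarrow\OO/\OO^p\rightarrow\T\rightarrow T_{Z'}\rightarrow0.
\end{equation}
\end{lem}

\begin{proof}
A vector field $\xi$ with $\xi(u_i)=a_iu_i$ belongs to $\T$ if and only if $\partial_ia_j=\partial_ja_i$ for all $i,j$. Lift the $a_i$ to $A$. By the previous proof, this is also the condition for the elements $(1+\hbar^ma_i)x_i$ to satisfy the relations modulo $\hbar^{m+2}$. The first statement thus follows from Lemma \ref{lem-hensel}.

Let $\phi(x_i)=(1+\hbar^ma_i)x_i$ with $m\geq 2$, and write $\phi(t_i)=z_it_i$ with $z_i\in1+\hbar^mR$. Taking determinants in $\phi(x_i)^p=z_it_i$ gives $z_i^{p^{2n}}=\det(1+\hbar^ma_i)^p$. By (\ref{eq-log}),
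\[
z_i\equiv1+p\hbar^m\tau(a_i)\pmod{p\hbar^{m+1}}.
\]
Hence $\phi$ acts on $R$ as stated, with $\bar{\xi}(t_i)=\tau(a_i)t_i$. The map $\xi\mapsto\bar\xi$ is surjective, as the $a_i$ may be arbitrary sections of $\OO^p$. Its kernel consists of the Hamiltonian vector fields, by the exactness of the Koszul complexes above.
\end{proof}

Let $\GG_m$ be the gerbe obtained from $\GG$ by identifying isomorphisms which are congruent modulo $\hbar^m$. A global object of $\GG_m$ determines a flat deformation $\A_m$ of the sheaf of algebras $\OO$ over $\fo/\hbar^m$. The gerbe $\GG_1$ has a unique global object.

\begin{prop}
\label{prop-quantization}
\begin{enumerate}
\item
\label{item-lift}
Every global object of $\GG_m$ lifts to $\GG_{m+1}$. A lift may be reglued by any class in $H^1(Z,\T)$.
\item
\label{item-limit}
A compatible sequence of global objects determines a smooth formal lift $\Y$ of $Z'$ over $\fo$, and a locally free $\OO_\Y$-algebra $\A$ lifting $F_*\OO_Z$, which is Azumaya after inverting $p$.
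\item
\label{item-roots}
If a positive power of a line bundle on $Z'$ lifts to $\Y$, then so does the line bundle itself.
\end{enumerate}
\end{prop}

\begin{proof}
(\ref{item-lift}) The local lifts of the given object form a gerbe with band $\T$. We need to show that its class in $H^2(Z,\T)$ vanishes \cite{Gi}.

Let $m=1$. Pass to the opposite algebra and twist the $\fo$-structure by $\zeta\mapsto\zeta^{-1}$. This operation takes each chart to itself, and so it defines an autoequivalence of $\GG_2$. It acts on the band by $-1$, since $\zeta^{-1}-1\equiv-\hbar$ modulo $\hbar^2$. The class is thus equal to its negative, and it vanishes because $p$ is odd.

Let $m\geq2$. By Lemma \ref{lem-automorphisms}, the centers of the charts glue to a lift of $Z'$ over $\fo/p\hbar^m$. By the same lemma, the image of our class in $H^2(Z',T_{Z'})$ is the obstruction to extending this lift over $\fo/p\hbar^{m+1}$. This obstruction vanishes, by (Q3). The map $H^2(\T)\rightarrow H^2(T_{Z'})$ is injective, by (\ref{eq-band}) and (Q2).

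(\ref{item-limit}) Take the limits of the glued centers and of the algebras $\A_m$. The stated properties hold in each chart.

(\ref{item-roots}) Modulo $\hbar^2$, a chart is isomorphic to $\OO[\hbar]/\hbar^2$ with the product $fg+\frac{\hbar}{2}\{f,g\}$, and $R$ corresponds to $\OO^p[\hbar]/\hbar^2$. The $p$-th power of $f+\hbar g$ in this algebra is $f^p$. The subring of $p$-th powers thus gives a canonical trivialization of the first order deformation $\Y/\hbar^2$. So every line bundle lifts modulo $\hbar^2$, and it does so uniquely, as $H^1(\OO_{Z'})=0$. The obstruction to lifting it to $\Y$ is additive and lies in
\[
H^2(\Y,1+\hbar^2\OO_\Y)\cong H^2(\Y,\OO_\Y),
\]
where the isomorphism is given by the logarithm. This group is torsion free, again because $H^1(\OO_{Z'})=0$.
\end{proof}

\section{Ordinary reductions}
\label{sec-reduction}

Let $(X,M,L)$ satisfy (\ref{eq-assumption}). Choose an algebraic family of such triples over a smooth base, whose Kodaira-Spencer map is surjective onto the annihilator of $M$ and $L$ in $H^1(T)$. Spread it out over an integral scheme $S$, smooth and of finite type over $\ZZ$. After a deformation we may assume that $X$ is the fiber over an embedding of the function field of $S$ in $\CC$. Shrinking $S$, we arrange the following.
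\begin{enumerate}
\item[(S1)] The Hodge and de Rham cohomology sheaves are locally free and the Hodge spectral sequence degenerates. In each fiber, $H^0(\Omega^2)$ is spanned by a closed non-degenerate form, $H^2(\OO)$ generates the algebra $H^*(\OO)$, and the pairing $H^1(T)\otimes H^1(\Omega^1)\rightarrow H^2(\OO)$ is perfect.
\item[(S2)] The fibration, the sheaf $\K$, and the line bundle $\lambda$ extend over $S$. In each fiber, Proposition \ref{prop-kernel} holds, the Kodaira-Spencer map is surjective as above, and (\ref{eq-obstruction-map}) is an isomorphism on the span of $M$ and $L$.
\end{enumerate}
The second condition in (\ref{eq-assumption}) can be read in \'{e}tale cohomology, and so it holds for all complex fibers over $S$.

\begin{lem}
\label{lem-ordinary}
Every component of $S_k$ contains a $k$-point whose fiber $Z$ satisfies (Q1), (Q2), and (Q3), for a suitable choice of $\omega$.
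\end{lem}

\begin{proof}
We first show that Frobenius acts non-trivially on $H^2(\OO)$ for the general fiber, following the argument for $K3$ surfaces \cite{Og}. The lowest step of the conjugate filtration of $H^2_{dR}$ is the Frobenius pullback of $H^2(\OO)$. It is locally generated by a horizontal section $v$. If Frobenius vanishes on $H^2(\OO)$ along a component, then $v$ lies in the step $F^1$ of the Hodge filtration. Its class in $F^1/F^2$ is then annihilated by the Kodaira-Spencer classes, so that $v=f_1M+f_2L+f_3\omega$ for some functions $f_i$. The derivatives of $\omega$ span, in $F^1/F^2$, a complement to $M$ and $L$ of rank $b_2-4>0$. Hence $f_3=0$. On the other hand, the Cartier isomorphism shows that $M$ and $L$ are independent in the next graded piece of the conjugate filtration. So $v=0$, a contradiction.

This gives (Q2). Frobenius is then bijective on $H^{2n}(\OO)$ as well. By duality the Cartier operator does not annihilate $\omega^n$, and so it does not annihilate $\omega$. We get (Q1) by rescaling $\omega$. Finally, a smooth proper variety with trivial canonical bundle, degenerate Hodge spectral sequence, and torsion free crystalline cohomology has unobstructed deformations in mixed characteristic \cite[Theorem A]{BT}. By (S1) this applies to every fiber over $S(k)$, in particular to $Z'$.
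\end{proof}

Now let $\sigma\in\Aut(\CC)$ fix the $c$-th roots of unity. Let $E_0\subset\CC$ be the algebraic closure of $\QQ$ in the function field of $S$. The connected components of $S_\CC$ correspond to the embeddings of $E_0$ in $\CC$. The inclusion gives the component of $X$, and $\sigma|_{E_0}$ gives that of $X^\sigma$. Let $E\subset\CC$ be a finite Galois extension of $\QQ$ containing $E_0$ and the $c$-th roots of unity. By Chebotarev's theorem, $\sigma|_E$ is the Frobenius element of unramified primes of $E$ of arbitrarily large residue characteristic $p$. For these,
\begin{equation}
\label{eq-congruence}
p\equiv1\pmod c.
\end{equation}
We choose such a prime so large that $S$ has points over it, that $\lambda$ is a $p$-integral combination of $M$ and $L$, and that the complex fibers over $S$ have no $p$-torsion in their cohomology. The prime gives an embedding of $E$ in $W[1/p]$. We fix an embedding of $\fo$ in $\CC$ which induces the inclusion of $E$.

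Choose $Z$ as in Lemma \ref{lem-ordinary}, over a $k$-point of $S$ lying over this prime. The $\fo$-points of $S$ lifting it belong to the component of $X$. The twist $Z'$ is again a fiber over $S(k)$, and the $\fo$-points lifting its base point belong to the component of $X^\sigma$. We write $M'$ and $L'$ for the line bundles on $Z'$, so that $F^*M'=M^p$ and $F^*L'=L^p$.

\begin{lem}
\label{lem-type}
Let $H$ be an ample line bundle on $Z$, which is a $p$-integral combination of $M$ and $L$ not divisible by $p$. The complex fiber of any lift of $(Z,H)$ over $\fo$ is deformation equivalent to $X$.
\end{lem}

\begin{proof}
The universal deformation ring of $Z$ is a power series ring over $W$, by \cite{BT}. The locus to which $H$ extends is defined by one equation. Its linear term is non-zero modulo $p$, since $H$ is non-zero in $H^1(Z,\Omega^1_Z)$. So this locus is again the formal spectrum of a power series ring over $W$. The family over it is projective, and the generic fiber of its base is geometrically connected. The family contains the given lift, as well as the lifts coming from $S(W)$.
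\end{proof}

\section{Lifting the moduli space}
\label{sec-lifting}

We keep $\sigma$, $p$, and $Z$ as above. Let $Z^\circ\subset Z$ be the open subset parametrizing the sheaves $\K_x$.

\begin{lem}
\label{lem-choice}
The sequence in Proposition \ref{prop-quantization} can be chosen so that, for every $m$, the following hold.
\begin{enumerate}
\item $M$ lifts to a locally free left $\A_m$-module $\N_m$ of rank one.
\item For every affine open set $T\subset Z^\circ$, the sheaf $\K|_{T\times Z}$ lifts to a flat family of $\A_m$-modules over a smooth lift $T_m$ of $T$ to $\fo/\hbar^m$.
\end{enumerate}
These lifts can be chosen compatibly in $m$.
\end{lem}

\begin{proof}
There is nothing to prove for $m=1$. Given the data for $m$, choose any lift to $\GG_{m+1}$. We use the obstruction theory of modules over a flat deformation of a sheaf of algebras \cite{Lo}. The obstruction to lifting $\N_m$ lies in $H^2(Z,\OO)$. The obstruction to lifting the family over $T_m$ lies in
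\[
\Ext^2_{T\times Z}(\K,\K)=H^0(T,\wedge^2T_Z).
\]
By (\ref{eq-ext}) the Kodaira-Spencer map of $\K$ is an isomorphism, and so the pair consisting of $T_m$ and the family is unique up to isomorphism. The local obstructions thus glue to an element of $H^0(Z^\circ,\wedge^2T_Z)$.

Reglue $\A_{m+1}$ by a class $\eta\in H^1(\T)$. The obstruction of a module then changes, up to sign, by the contraction of its Atiyah class with the image of $\eta$ in $H^1(T_Z)$. Our pair of obstructions thus changes by the value of (\ref{eq-obstruction-map}). The classes of $M$ and $L$ lie in the image of $H^1(\T)$, being represented by cocycles of closed $1$-forms. By (S2) we can therefore make both obstructions vanish.
\end{proof}

Let $(\Y,\A)$ be the resulting pair, and let $\N$ be the limit of the modules $\N_m$.

\begin{lem}
\label{lem-center}
$\Y$ is the completion of the fiber over an $\fo$-point of $S$. In particular, its complex fiber $Y$ is deformation equivalent to $X^\sigma$.
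\end{lem}

\begin{proof}
The line bundle $\det_{\OO_\Y}(\N)\otimes\det_{\OO_\Y}(\A)^{-1}$ lifts the norm of $M$ under $F$, which is the $p^{2n-1}$-th power of $M'$. So $M'$ lifts, by Proposition \ref{prop-quantization}(\ref{item-roots}). Hence $\Y$, $\A$, and $\N$ are algebraic, and $Y$ is irreducible holomorphic symplectic, by the proof of Lemma \ref{lem-type}.

By Lemma \ref{lem-choice}, the sheaf $F_*\K_x$ lifts to $\Y$. Identify the $l$-adic cohomology of $Z'$ with that of $Y$, for a prime $l\neq p$. The support of the lifted sheaf shows that $L'^n$ is an algebraic class on $Y$. By (\ref{eq-fujiki}) we have $L'^nM'^{n-1}=(aL'+a'M')M'^{2n-2}$, with $a,a'\in\QQ$ and $a\neq0$. The hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes show that $L'$ is a rational divisor class on $Y$. So a power of $L'$ lifts over a finite extension of $\fo$. Taking norms, a power lifts to $\Y$, and hence so does $L'$. Finally, $S$ is smooth and its Kodaira-Spencer map is surjective, so every lift of $(Z',M',L')$ comes from $S$.
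\end{proof}

In particular, we have a fibration $\Y\rightarrow\PP^n_\fo$. Modules over $\A/\hbar=F_*\OO_Z$ are just sheaves on $Z$, and the $\K_x$ are stable modules with respect to $M'$. Their Hilbert polynomial takes the value $1$ at $0$. So the semistable $\A$-modules with this polynomial are stable, and they have a fine moduli space \cite{Si,La}. It is projective over $\fo$, since $\A$ is coherent. By Proposition \ref{prop-kernel}, $Z^\circ$ is open in its special fiber. By Lemma \ref{lem-choice}, the moduli space is smooth over $\fo$ along $Z^\circ$.

Let $\M$ be the reduced irreducible component containing $Z^\circ$. Its generic fiber has smooth rational points, and so $\M_\CC$ is irreducible. Let $\U$ be the universal module, normalized so that $\det Rp_{1*}\U$ is trivial. It restricts to $\K$ over $Z^\circ$.

The Euler characteristic of $\U_z\otimes M'^i\otimes L'^j$ does not depend on $j$, so the support of each module $\U_z$ has finite image in $\PP^n$. The modules are simple, and so local functions on $\PP^n$ act on them by scalars. This defines a morphism
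\[
\rho:\M\rightarrow\PP^n_\fo,
\]
such that $\U_z$ is a sheaf on the fiber over $\rho(z)$. On $Z^\circ$ it is the composition of the fibration with the Frobenius morphism of $\PP^n$. In particular, $\rho$ is flat along $Z^\circ$.

\begin{lem}
\label{lem-twist}
$\M_\CC$ is bimeromorphic over $\PP^n$ to a degenerate twistor deformation $Y_\xi$ of $Y$.
\end{lem}

\begin{proof}
The Brauer class of $\A$ on $Y$ has $p$-power order, and $H^3(Y,\ZZ)$ has no $p$-torsion. So $\A=\SheafEnd(\E)$, where $\E$ is a vector bundle of rank $p^n$ twisted by $\exp(\beta)$, for a \v{C}ech $2$-cocycle $\beta$ with values in $\OO_Y$. Cover $\PP^n$ by small balls $B_i$, with preimages $Y_i$. The class of $\beta$ is a multiple of $\bar{\omega}$, which vanishes on the smooth fibers. By (F1) it vanishes on $Y_i$.

Write $\beta$ as a coboundary on each $Y_i$. This untwists $\E$ to vector bundles $\E_i$ on $Y_i$. They differ on overlaps by the exponentials of a cocycle with values in $R^1\pi_*\OO_Y$. By (F1) we can write
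\begin{equation}
\label{eq-untwist}
\E_i\cong\E_j\otimes\cP_{\xi_{ij}/c}
\end{equation}
for a cocycle $(\xi_{ij})$ with values in $\Omega^1_{\PP^n}$. Writing $\beta$ as the coboundary of a smooth cochain on all of $Y$, we see that the classes $c_1(\E_i)$ are restrictions of one class in $H^2(Y,\ZZ)$. By (\ref{eq-assumption}), this class restricts to $sM'$ on the smooth fibers, for some $s\in\ZZ$.

Over $B_i$ we have $\U=\E_i\otimes G_i$ for a family $G_i$ of coherent sheaves on the fibers of $Y_i$. Consider an $\fo$-point $z$ of $\M$ reducing to a point $x$ of a smooth fiber of $Z^\circ$. Such points are Zariski dense. The reduction of $\U_z$ is the direct image of $V_x$ under the Frobenius morphism of that fiber. It is a vector bundle of rank $p^nr$ and of slope $M'/(pc)$. Hence the general member of $G_i$ is a vector bundle of rank $r$ and of slope
\[
\left(\frac1{pc}-\frac{s}{p^n}\right)M'=\left(\frac1c+t\right)M',
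\qquad t:=\frac{1-p}{pc}-\frac{s}{p^n}.
\]
The congruence (\ref{eq-congruence}) shows that $t\in\ZZ[1/p]$. On the other hand, $p$ divides neither $r$ nor $c$, nor the restriction of $M'$ to a fiber. The integrality of the first Chern class thus shows that $t\in\ZZ$. Tensoring $\E$ with a power of $M'$, we may assume that $t=0$.

The general member $G$ of $G_i$ is simple. The space $H^1(\SheafEnd(G))$ is the tangent space to a fiber of $\rho$, and it has dimension $n$ by generic smoothness. So $G$ is semi-homogeneous \cite[Theorem 5.8]{Mu1}. It is therefore isomorphic to $V_y$ for a unique point $y$ of the fiber. We get a generically bijective map $f_i:\M_\CC|_{B_i}\dashrightarrow Y_i$. It is bimeromorphic. Indeed, extend the family $\{V_y\}$ to a coherent sheaf over the singular fibers. The closure of the graph of $f_i$ is then a component of the closure of the analytically constructible set where $\Hom(V_y,G_{i,z})\neq0$.

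By (\ref{eq-untwist}) we have $G_j\cong G_i\otimes\cP_{\xi_{ij}/c}$. Equation (\ref{eq-semi-homogeneous}) now gives $f_i=g_{\xi_{ij}}\circ f_j$. So the maps $f_i$ glue to a bimeromorphic map onto $Y_\xi$.
\end{proof}

The manifold $Y_\xi$ is K\"{a}hler, by (F2), and Moishezon. Hence it is projective. We have no control over the special fiber of $\M$ outside $Z^\circ$, and so we replace $\M$ by another model.

\begin{lem}
\label{lem-lift}
There is a line bundle $H$ as in Lemma \ref{lem-type}, and a lift of $(Z,H)$ over $\fo$, whose complex fiber is birational to $Y_\xi$.
\end{lem}

\begin{proof}
The line bundle $\det Rp_{1*}\SheafHom_\A(\N,\U)$ on $\M$ restricts to $\lambda$ on $Z^\circ$. Let $H$ be the tensor product of it, or of its inverse, with $\rho^*\OO(a)$, where $a$ is large. By (\ref{eq-lambda-class}), for the correct sign, $H|_{Z^\circ}$ extends to an ample line bundle $\pm\lambda+paL$ on $Z$, which is not divisible by $p$.

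The general fiber of $\rho$ is connected, by Lemma \ref{lem-twist}, and hence so are all its fibers. Now $Z^\circ$ is open in $\M_k$ and proper over its image, so it is a union of fibers. Consequently, there is an open neighborhood of this image in $\PP^n_\fo$ whose preimage $U\subset\M$ has the following properties: $U$ is smooth over $\fo$, $U_k=Z^\circ$, $\rho|_U$ is flat, and $H|_U$ is relatively ample. The complement of this neighborhood has codimension at least $2$ in the special fiber, hence also in the generic fiber. Choose a general line $\ell$ defined over $\fo$ inside it. Then $U_\ell$ is flat and projective over $\fo$, and $H$ is ample on it.

We claim that $U_\CC\dashrightarrow Y_\xi$ is an isomorphism in codimension one. The volume form of $Y_\xi$ pulls back to a regular form on $U_\CC$. The canonical bundle of $U$ is trivial on $Z^\circ$, so it has $H$-degree zero on the fibers of $U_\ell$ over $\fo$. Every divisor in $U_\CC$ meets $U_{\ell,\CC}$. The form thus has no zeros, and no divisor of $U_\CC$ is contracted. Conversely, every prime divisor of $Y_\xi$ has a center on $U_\CC$, since its image in $\PP^n$ has codimension at most one. If this center were not a divisor, then the volume form of $Y_\xi$ would have a zero. This proves the claim.

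The strict transform of $H$ on $Y_\xi$ is thus relatively big and movable. After finitely many flops over $\PP^n$ it becomes relatively semiample \cite{BCHM}. The resulting variety $Y^+$ is again smooth \cite{Na}, and so it is irreducible holomorphic symplectic, of the deformation type of $X^\sigma$. Over $\rho(U_\CC)$ it has a small birational morphism onto the smooth variety $U_\CC$, which must be an isomorphism. So $U_\CC$ is an open subset of $Y^+$ with complement of codimension at least $2$. Increasing $a$, we may assume that the extension $H^+$ of $H$ to $Y^+$ is nef and big.

We compare next the polynomials $\chi(Z,H^m)$ and $\chi(Y^+,(H^+)^m)$. Let $D$ denote the pullback of the hyperplane class by $\rho$. On $Z$ it is $pL$. It is isotropic on both varieties. The numbers $H^nD^n$ and $H^{n+1}D^{n-1}$ can be computed on $U_\ell$, and so they are the same for $Z$ and $Y^+$. Equation (\ref{eq-fujiki}) gives
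\[
H^{2n}=\gamma_n\,\frac{(H^{n+1}D^{n-1})^n}{(H^nD^n)^{n-1}},
\]
where $\gamma_n$ depends only on $n$. This holds on $Z$ as well, by specialization from $X$. So the volumes agree. The Euler characteristic of a line bundle is a polynomial in its Beauville-Bogomolov-Fujiki square \cite{Hu}. For nef and big line bundles it is therefore a function of the volume, which depends only on the deformation type. This function can be read off from the Hilbert polynomial of a single polarization, and so it is the same for $X$ and $X^\sigma$. The two polynomials are thus equal.

Replace $H$ by a large power prime to $p$, so that its section ring on $Z$ is generated in degree one and its positive powers have no higher cohomology on $Z$. The Kawamata-Viehweg vanishing theorem on $Y^+$ now yields
\[
h^0(U_\CC,H^m)=h^0(Y^+,(H^+)^m)=h^0(Z,H^m),\qquad m\geq1.
\]
The $\fo$-module $H^0(U,H^m)$ is torsion free, $\hbar$-adically separated, and of finite rank. It is thus free. Its reduction modulo $\hbar$ injects into $H^0(Z^\circ,H^m)=H^0(Z,H^m)$, and the displayed equality shows that this injection is bijective. Hence
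\[
\Proj\bigoplus_{m\geq0}H^0(U,H^m)
\]
is a flat projective lift of $(Z,H)$. Its complex fiber is birational to $Y^+$, since $H^+$ is big.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm-main}}]
By Lemma \ref{lem-action} we may replace $X$ by any projective deformation, and so we may assume that it is as in section \ref{sec-reduction}. The hypothesis means that $\sigma$ acts on the roots of unity of order $c=2e$ either trivially or by inversion.

In the first case the constructions above apply. Let $X_1$ be the complex fiber of the lift in Lemma \ref{lem-lift}. It is deformation equivalent to $X$, by Lemma \ref{lem-type}. It is birational to $Y_\xi$, hence deformation equivalent to it \cite{Hu}. The latter is a deformation of $Y$, by (F2), and $Y$ is deformation equivalent to $X^\sigma$, by Lemma \ref{lem-center}.

In the second case the first one applies to the composition of $\sigma$ with complex conjugation. So $X$ is deformation equivalent to the complex conjugate of $X^\sigma$, which is joined to $X^\sigma$ by a twistor line.
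\end{proof}

\begin{rem}
\label{rem-congruence}
The congruence (\ref{eq-congruence}) enters only through the computation of the slope in Lemma \ref{lem-twist}. For other large primes that computation gives bundles of slope $uM'/c$, where $pu\equiv1$ modulo $c$. Their relative moduli space has the same general fibers as $Y$, but we do not know that it is birational to a deformation of $Y$. This is the reason that our argument does not decide whether all conjugates are deformation equivalent when $e>3$.
\end{rem}

\end{document}
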